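# Manifolds whose Injectivity Radius Equals their Diameter

Claude

*Autonomous unpublished manuscript*

*2020 Mathematics Subject Classification.* 53C20, 53C22, 53C35.

*Key words and phrases.* Blaschke manifold, closed geodesics, Jacobi fields, loop spaces, Morse theory.

**Abstract.** We prove the Blaschke conjecture: a closed Riemannian manifold whose injectivity radius equals its diameter is a compact symmetric space of rank one.

## 1. Introduction

Throughout, $M$ is a closed connected smooth Riemannian manifold of dimension $d\ge2$. It is called a *Blaschke manifold* if its injectivity radius equals its diameter. Round spheres and the symmetric projective spaces have this property, and the Blaschke conjecture asserts that there are no other examples (see [B] and the survey [M]). We prove this conjecture.

**Main Theorem.** *Up to a constant factor, every Blaschke manifold is isometric to $S^d$, $\mathbf RP^d$, $\mathbf CP^m$, $\mathbf HP^m$ or $\mathbf{Ca}P^2$ with its symmetric metric.*

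Nothing is assumed about the curvature or the topology of $M$. Thus we also obtain the topological form of the conjecture, which was studied by Gluck, Warner and Yang [GWY] among others.

**Corollary.** *Every Blaschke manifold is diffeomorphic to a compact symmetric space of rank one.*

We recall the closest earlier results. Green [G] settled the case of surfaces. The work of Berger and Kazdan ([B, Appendices D, E], [BK]), Weinstein [W] and Yang [Y1] then gave

**Theorem A.** *A Blaschke manifold with the cohomology of a sphere or of a real projective space has constant curvature.*

For the other projective spaces, the conclusion was known under extra hypotheses such as the following.

**Theorem B** (*Rovenskii–Toponogov* [RT], see also [SSW]; *Su–Sun–Wang* [SuSW]). *A simply connected Blaschke manifold of diameter $\pi/2$ is symmetric if its sectional curvature is everywhere $\le4$, or everywhere $\ge1$.*

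Theorem A combines a sharp lower bound for the volume with a topological computation of the volume. We follow the same plan. To our knowledge, the lower bound has been missing for the complex, quaternionic and Cayley types. The difficulty is that some Jacobi fields vanish halfway around a closed geodesic while the others do not, and the two kinds need not stay orthogonal.

One step of our proof borrows the device used by Itokawa and Kobayashi [IK] to characterize the sphere, which they trace back to Araki [A]. They cut a closed geodesic at two antipodal points and treat the Jacobi fields on the two halves independently. This produces an unstable simplex representing the first homotopy group of the loop space relative to the constant loops.

We use the device in Lemma 6. A similar cut appears in §3, where the fields vanishing at both cut points are estimated on each half separately, and the remaining fields on the whole geodesic. In §4, the unstable simplexes of all the closed geodesics are assembled into a sphere bundle, from which we compute the volume.

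The resulting value of the volume is known as the weak Blaschke conjecture and is the subject of papers of Yang [Y2] and Reznikov [R1, R2]. We claim no priority for that statement. We prove it in full because we need it with no assumption on the homeomorphism type.

## 2. Preliminaries

We normalize the diameter to be $\pi/2$. The unit tangent bundle is $UM$, and $c_v$ is the geodesic with initial vector $v\in UM$. Jacobi fields are always normal. Cohomology is integral unless otherwise stated.

**Theorem C** ([B, Chapters 5 and 7]). *For a Blaschke manifold $M$ there is an integer $k$ with the following properties.*

(a) *Every geodesic is closed, with least period $\pi$.*

(b) *The set $\mathcal C$ of pairs of points at distance $\pi/2$ is a submanifold of $M\times M$ of codimension $k$. It fibers over the first factor, with the cut loci as fibers. If $\nu$ is the normal bundle of these fibers in $M$, then $v\mapsto(c_v(0),c_v'(\pi/2))$ identifies $UM$ with the sphere bundle $S(\nu)$.*

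(c) *If $k=1$ or $k=d$, then $M$ has the cohomology of $\mathbf RP^d$ or $S^d$. Otherwise $M$ is simply connected and $H^*(M)=\mathbf Z[x]/(x^{m+1})$, where $\deg x=k$, $d=km$ and $m\ge2$. In that case $k\in\{2,4,8\}$, and $m=2$ if $k=8$.*

By Theorem A we may assume $1<k<d$. Let $M_0$ be the symmetric projective space with the same $k$, $m$ and diameter, and put
$$n=d-1,\qquad \kappa=k-1.$$
All Jacobi fields are $\pi$-periodic. Hence the only point conjugate to $s$ in $(s,s+\pi)$ is $s+\pi/2$, and its multiplicity is $\kappa$. The Jacobi fields along $c_v$ vanishing at $0$ and $\pi/2$ form a bundle $\mathcal K$ over $UM$. By (b), $\nu$ pulls back to $\mathbf R\oplus\mathcal K$.

Let $x_1,x_2$ be the pullbacks of $x$ from the two factors of $M\times M$. The complement of a cut locus is a cell. So the Leray–Hirsch theorem shows that the monomials $x_1^ix_2^j$ with $i\le m$, $j<m$ form a basis of $H^*(\mathcal C)$. Since $\mathcal C$ misses the diagonal, its dual class is $x_1-x_2$ for a suitable orientation, and on $\mathcal C$
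$$e(\nu)=x_1-x_2,\qquad \sum_{i=0}^m x_1^ix_2^{m-i}=0 .$$
The bundle $\nu$ is also the normal bundle of $\mathcal C$ in $M\times M$, so its Pontryagin classes are symmetric in $x_1,x_2$. Both $x_1$ and $x_2$ pull back to $x$ on $UM$.

Let $G$ be the manifold of oriented geodesics. Write the circle bundle $UM\to G$ as $S(\eta)$, and let $e\in H^2(G)$ be the Euler class of the plane bundle $\eta$.

**Theorem D** (*Weinstein* [W]). $\displaystyle \operatorname{vol}(M)\operatorname{vol}(S^{n})=\frac{\pi^d}{n!}\Big|\int_Ge^{n}\Big|$.

Let $\Omega$ be the free loop space, with $M\subset\Omega$ the constant loops. The energy is an $S^1$-invariant Morse–Bott function; see [K] for the general theory. The $j$-fold geodesics form a critical manifold diffeomorphic to $UM$. Since all Jacobi fields are periodic, its index is the number of interior conjugate points, namely $\kappa+(j-1)(n+\kappa)$.

Finally, let $L$ denote the Hirzebruch class. Besides the signature theorem we shall use

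**Theorem E.** (a) ([CHS]) *The signature is multiplicative in bundles of closed oriented manifolds for which the fundamental group of the base acts trivially on the cohomology of the fiber.*

(b) ([AS, §6]) *The equivariant signature of an orientation preserving involution of a closed $4j$-manifold is the signature of the self-intersection of its fixed set.*

## 3. Proof of the Main Theorem

The following statement will be established in §4.

**Lemma 1.** $\operatorname{vol}(M)=\operatorname{vol}(M_0)$.

Fix a geodesic and a parallel orthonormal normal frame along it. Let $J(s,t)$ be the matrix solution of the Jacobi equation in $t$ with $J(s,s)=0$ and $\partial_tJ(s,s)=I$. The work of this section is to prove

**Lemma 2.** *For $0<r<\pi/2$,*
$$\frac1\pi\int_0^\pi\log\det J(s,s+r)\,ds\ \ge\ \log(\sin^nr\cos^\kappa r).$$
*If equality holds, the curvature matrix of the Jacobi equation is constant on $[0,\pi/2]$, with eigenvalues $1$ and $4$.*

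We need three more lemmas. Let $\mathbf R^n=D\oplus K$ be an orthogonal splitting. If $X$ is a symmetric form whose restriction $X_D$ is positive definite, its Schur complement is the form on $K$ given by
$$X^\sharp(y,y)=\min_{w\in D}X(y+w,y+w).$$
The form $X$ itself may be indefinite.

**Lemma 3.** *For such forms, $\det X=\det X_D\det X^\sharp$, the nullities of $X$ and $X^\sharp$ agree, and*
$$(X+Y)^\sharp\ge X^\sharp+Y^\sharp .$$
*Likewise $(\int X)^\sharp\ge\int X^\sharp$ for a continuous family. Equality holds only if, for each $y$, the minimizing $w$ is the same throughout the family.*

*Proof.* Completing the square gives the first two assertions. The others hold because the minimum of a sum is at least the sum of the minima, and each minimizer is unique. $\Box$

For $0<r<\ell$, let $\mathcal I(\ell)$ be the family of intervals
$$(s,s+r),\quad 0<s<\ell-r,\qquad\text{and}\qquad (s,s+\ell-r),\quad 0<s<r,$$
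with the measure $ds$. Its mass is $\ell$, and almost every point of $(0,\ell)$ occurs twice as an endpoint. The next lemma is the argument of Berger and Kazdan [BK] in logarithmic form.

**Lemma 4.** *Let $Q$ be a continuous positive definite $j\times j$ matrix function on $(0,\ell)$. Put $Q_0(\tau)=\sin^2(\pi\tau/\ell)\,Q(\tau)$, and assume that $\log\det Q_0$ is bounded. Then*
$$\int_{(s,t)\in\mathcal I(\ell)}\log\det\Big(\int_s^tQ\Big)-\int_0^\ell\log\det Q\ \ge\ j\ell\log\Big(\frac\ell\pi\sin\frac{\pi r}\ell\Big),$$
*with equality only if $Q_0$ is constant.*

*Proof.* Rescale so that $\ell=\pi$. Every interval of the family has $\sin(t-s)=\sin r$, so
$$d\mu_{s,t}=\frac{\sin s\,\sin t}{\sin r\,\sin^2\tau}\,d\tau$$
is a probability measure on $(s,t)$. By the strict concavity of $\log\det$,
$$\log\det\int_s^tQ\ \ge\ j\log\frac{\sin r}{\sin s\sin t}+\int\log\det Q_0\,d\mu_{s,t},$$
with equality only if $Q_0$ is constant on $(s,t)$.

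The lemma follows by integration over $\mathcal I(\pi)$, provided the measures $\mu_{s,t}$ add up to $d\tau$. To check this, let $F(\tau)$ be the integral of $\sin s\sin t$ over the intervals containing $\tau$. Then $F(0)=0$ and
$$F'(\tau)=\sin\tau\,\big(\sin(\tau+r)-\sin(\tau-r)\big).$$
Hence $F(\tau)=\sin r\sin^2\tau$, as required. $\Box$

*Cutting the geodesic at $0$ and $\pi/2$.* Put $A(t)=J(0,t)$, $K=\ker A(\pi/2)$ and $D=K^\perp$. Let $C$ be the matrix solution with $C(0)=I$ and $C'(0)=0$. On $(0,\pi)\setminus\{\pi/2\}$ define
$$S=-A^{-1}C,\qquad P=(A^TA)^{-1}.$$
The Wronskian identities show that $S$ is symmetric and $S'=P$. Comparing initial values at $t=s$ gives
$$J(s,t)=A(t)\,\big(S(t)-S(s)\big)\,A(s)^T, \tag{1}$$
also when $s$ and $t$ lie in different halves.

The space $A'(\pi/2)K$ is the orthogonal complement of the image of $A(\pi/2)$. Thus, near $\pi/2$,
$$A(t)=\tilde A(t)\,\big(I_D\oplus(t-\tfrac\pi2)I_K\big)$$
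with $\tilde A$ smooth and invertible. So $S_D$ and $P_D$ extend smoothly across $\pi/2$, and $P_D$ stays positive definite. Writing $X(s,t)=S(t)-S(s)$, we have
$$X(s,t)_D=\int_s^tP_D>0\qquad(s<t). \tag{2}$$

Put $Q=P^\sharp$. Then $\det P_D\det Q=(\det A)^{-2}$, and $\sin^2t\,P(t)\to I$ as $t\to0$ or $\pi$. It follows that Lemma 4 applies to $P_D$ on $(0,\pi)$, and to $Q$ on each half.

**Lemma 5.** *Let $0<s<t<\pi/2$, and put $s'=s+\pi/2$, $t'=t+\pi/2$. Then*
$$X(s,t)^\sharp\ge\int_s^tQ,\qquad X(s',t')^\sharp\ge\int_{s'}^{t'}Q,$$
$$-X(t,s')^\sharp\ge\int_s^tQ,\qquad X(s,t')^\sharp\ge\int_{s'}^{t'}Q .$$

*Proof.* The first line is Lemma 3. The points $s$ and $s'$ are conjugate with multiplicity $\kappa$, so $X(s,s')$ has nullity $\kappa=\dim K$ by (1). Hence
$$X(s,s')^\sharp=0 .$$
By (2), Lemma 3 applies to the two sums
$$X(s,s')=X(s,t)+X(t,s'),\qquad X(s,t')=X(s,s')+X(s',t').$$
This gives the second line. $\Box$

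*Proof of Lemma 2.* The function $|\det J(s,t)|$ is symmetric and is $\pi$-periodic in each variable. By (1) and (2), the integral $\int_0^\pi\log\det J(s,s+r)\,ds$ therefore equals
$$\Big[\int_{\mathcal I(\pi)}\log\det\int_s^tP_D-\int_0^\pi\log\det P_D\Big]+\Big[\int_{\mathcal I(\pi)}\log|\det X(s,t)^\sharp|-\int_0^\pi\log\det Q\Big].$$
By Lemma 4, the first bracket is at least $(n-\kappa)\pi\log\sin r$.

In the second bracket, Lemma 5 bounds $|\det X^\sharp|$ from below by the determinant of the integral of $Q$ over the interval shown in the last column.

| Interval of $\mathcal I(\pi)$ | Range of $s$ | Interval for $Q$ |
|---|---|---|
| $(s,\ s+r)$ | $0<s<\frac\pi2-r$ | $(s,\ s+r)$ |
| $(s,\ s+r)$ | $\frac\pi2-r<s<\frac\pi2$ | $(s+r-\frac\pi2,\ s)$ |
| $(s,\ s+r)$ | $\frac\pi2<s<\pi-r$ | $(s,\ s+r)$ |
| $(s,\ s+\pi-r)$ | $0<s<r$ | $(s+\frac\pi2,\ s+\pi-r)$ |

The first two rows give exactly the family $\mathcal I(\pi/2)$, and the last two give its translate by $\pi/2$. Applying Lemma 4 on each half, we find that the second bracket is at least $\kappa\pi\log(\frac12\sin2r)$. This proves the inequality.

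Suppose equality holds. Then $\sin^2t\,P_D$ and $\sin^22t\,Q$ are constant on $(0,\pi/2)$. By Lemma 3, so are the minimizers defining $P^\sharp$. Since $t^2P\to I$ at $0$, these minimizers vanish. Thus
$$A^TA=\Delta^2,\qquad \Delta=\sin t\,I_D\oplus\tfrac12\sin2t\,I_K .$$
Write $A=O\Delta$ with $O$ orthogonal. As $A^TA'$ is symmetric, the skew matrix $O^TO'$ is symmetric, so $O$ is constant. Hence $A=\Delta$, and the curvature matrix is $I_D\oplus4I_K$. $\Box$

We now finish the proof of the Main Theorem. The geodesic flow preserves the Liouville measure. So Lemma 2 and Jensen's inequality show that the mean of $\det J(0,r)$ over $UM$ is at least $\sin^nr\cos^\kappa r$. Every geodesic minimizes exactly up to length $\pi/2$, and therefore
$$\operatorname{vol}(M)^2=\int_{UM}\int_0^{\pi/2}\det J(0,r)\,dr\,dv\ \ge\ \operatorname{vol}(M)\operatorname{vol}(S^n)\int_0^{\pi/2}\sin^nr\cos^\kappa r\,dr .$$
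The right side is $\operatorname{vol}(M)\operatorname{vol}(M_0)$. By Lemma 1 and continuity, equality holds in Lemma 2 for every geodesic and every choice of origin. Hence the curvature is positive and $(\nabla_vR)(\cdot,v)v=0$ for all $v$. The latter condition is equivalent to $\nabla R=0$. Being simply connected, $M$ is a symmetric space of rank one. It remains to prove Lemma 1.

## 4. Proof of Lemma 1

By Theorem D, it suffices to show that the ring $H^*(G)$, together with the class $e$, depends only on $k$ and $m$. Everything below applies to $M_0$ as well as to $M$.

*The bundle of unstable simplexes.*

**Lemma 6.** *There are an oriented vector bundle $V$ of rank $\kappa$ over $G$ and a map $f:E=S(\eta\oplus V)\to M$ such that*

(i) *$V$ pulls back to $\mathcal K$ on $UM$;*

(ii) *$f$ is the projection on $S(\eta)=UM$;*

(iii) *$y=f^*x$ has integral $1$ over the fibers of $E$.*

*Proof.* The negative bundle of the first critical manifold is $S^1$-equivariant, so it descends to a bundle $V$ on the simply connected manifold $G$.

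Given $Y\in\mathcal K_v$, take the field equal to $Y$ on the first half of $c_v$ and to $-Y$ on the second half, as in [IK]. The index form vanishes on this field. If $Y\ne0$, the field has a corner, so it is not in the kernel of the index form. Its projection to the negative eigenspace is therefore nonzero. This proves (i).

There are no shorter closed geodesics, so the gradient flow gives an equivariant map
$$\big(UM\times_GD(V),\ UM\times_GS(V)\big)\to(\Omega,M).$$
The next index exceeds $\kappa+1$, so each disc generates $\pi_\kappa(\Omega,M)=\pi_k(M)$. Now evaluate the loops at time $0$. The resulting map is constant on the circles lying over $S(V)$, and collapsing these circles gives $E$. This proves (ii), and (iii) for one of the two orientations of $V$. $\Box$

The even cohomology of $UM$ is $\mathbf Z[x]/(x^{m+1},(m+1)x^m)$. Its odd cohomology has a basis $\theta,x\theta,\dots,x^{m-1}\theta$ with $\deg\theta=d+k-1$.

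Put $H=H^*(G)$. The Gysin sequence of $UM\to G$ shows that $H$ agrees with a polynomial ring $\mathbf Z[e,u]$ in degrees $<d$, where $u$ pulls back to $x$. By Poincaré duality, $H$ is torsion free and lies in even degrees. The Gysin sequence then shows that $H/eH=H^{\rm even}(UM)$, so $e$ and $u$ generate $H$. It also shows that the annihilator of $e$ is $zH$, where $z\in H^{d+k-2}$ is the fiber integral of $\theta$.

Define $a,b\in H$ by $y^2=ay-b$, and put
$$h_0=1,\qquad h_1=a,\qquad h_{j+1}=ah_j-bh_{j-1}.$$
Then $y^{j+1}=h_jy-bh_{j-1}$. Since $y^{m+1}=0$, we have $h_m=h_{m+1}=0$.

The Euler class of the vertical tangent bundle of $E$ has fiber integral $2$, and its square is the pullback of $p_{k/2}(\eta\oplus V)$. So this class is $2y-a$, and
$$a^2-4b=e^2p_{k/2-1}(V). \tag{3}$$
It vanishes on $S(\eta)$, so $a$ and $b$ pull back to $2x$ and $x^2$ there. With $\varepsilon=e^{k/2}$, we may therefore represent them by integral polynomials
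$$a=2u+\alpha\varepsilon,\qquad b=u^2+\beta u\varepsilon+\gamma\varepsilon^2 .$$

**Lemma 7.** *We have $H=\mathbf Z[e,u]/(h_m,h_{m+1})$. One can choose $u$ so that*
$$a=2u+\varepsilon,\qquad a^2-4b=\varepsilon(\lambda\varepsilon+\mu a),$$
*where $\lambda=\pm1$ and $\mu$ is an integer with $\lambda\equiv\mu+1\pmod 4$.*

*Proof.* Let $\hat H=\mathbf Z[e,u]/(h_m,h_{m+1})$. Since $h_j\equiv(j+1)u^j$ modulo $e$, the surjection $\hat H\to H$ is bijective modulo $e$. By induction on the degree, it is bijective in degrees $<d+k$. The same induction works in all degrees once we know that $ez=0$ in $\hat H$.

Let $i:S(V)\to E$ be the inclusion. Pull the Thom class of $TM$ back by $f$ to a class
$$w\in H^d(E,S(\eta))\cong H^{d-2}(S(V)).$$
Then $i_!w=(m+1)y^m$. The coboundary of $\theta$ is $\pm x$ times the Thom class, so $yw=\pm z$.

Both $H^*(E)$ and $H^*(S(V))$ are free $H$-modules of rank two. The matrices of $i_!$ and of multiplication by $y$, the identity $i_!\circ y=y\circ i_!$, and the two identities just obtained involve only degrees $<d+k$. They therefore lift to $\hat H$. There we get
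$$\pm ez=i_!(yw)=(m+1)y^{m+1}=0 .$$
Thus $\hat H=H$.

In particular $\hat H/p\hat H$ is finite for every prime $p$. So the forms $a$ and $b$ have no common projective zero in any characteristic, and their resultant $\alpha^2-2\alpha\beta+4\gamma$ is $\pm1$. Hence $\alpha$ is odd, and a change of $u$ makes $\alpha=1$. Finally take $\mu=2-2\beta$ and $\lambda=2\beta-1-4\gamma$. $\Box$

It remains to determine $\lambda$ and $\mu$. Replacing $x$ by $-x$ changes the sign of $\mu$. Multiplication by $e^2$ is injective into degree $2k$, so (3) gives
$$p_{k/2-1}(V)=e^{k/2-2}(\lambda\varepsilon+\mu a)\qquad(k=4,8). \tag{4}$$
If $k=2$, then (3) gives $\lambda=1$ and $\mu=0$. This proves Lemma 1 in the complex case.

*The quaternionic case.* Let $k=4$. By (4) and Lemma 6(i), $p_1(\nu)=\mu(x_1+x_2)$. The bundle $\nu$ is spin. Let $\pm s_1$ and $\pm s_2$ be the Chern roots of its half-spin bundles. Then $e(\nu)=s_1^2-s_2^2$ and $p_1(\nu)=2(s_1^2+s_2^2)$, so
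$$s_1^2=x_1+t(x_1+x_2),\qquad s_2^2=x_2+t(x_1+x_2),\qquad \mu=4t+2,$$
with $t$ an integer. Hence $\lambda=-1$. We choose the sign of $x$ so that $t$ is even, and must show that $t=0$.

Write $v_2$ for the $2$-adic valuation. Congruences below are taken in the ring $\mathbf Z_{(2)}$ of fractions with odd denominator.

**Lemma 8.** $v_2(t)\ge m-2$.

*Proof.* Let $\zeta=x+\cdots$ be the Chern character of an element of $K(M)$, and let $\zeta_1,\zeta_2$ be its pullbacks to $\mathcal C$. They generate the image of $K(\mathcal C)$. Thus $2\cosh s_1-2=F(\zeta_1,\zeta_2)$ for an integral polynomial $F$. This is an identity of power series in $x_1,x_2$ modulo terms of degree $m$.

Differentiate it with respect to $x_2$ and set $x_2=0$. With $s^2=(1+t)x_1$, we find that $t\sinh s/s$ is an integral series in $\zeta_1$ modulo degree $m-1$. Since $1+t$ is odd, it is then also a series over $\mathbf Z_{(2)}$ in
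$$\xi=2\cosh s-2=F(\zeta_1,0)$$
to the same order. Now
$$\frac s{\sinh s}=\sum_{j\ge0}\frac{j!^2}{(2j+1)!}(-\xi)^j .$$
As a series in $\xi/2$, this is congruent to $1+\xi/2$ modulo $2$. Hence the coefficient of $\xi^j$ in its reciprocal has valuation $-j$. Take $j=m-2$. $\Box$

**Lemma 9.** $t=0$.

*Proof.* For a power series $F(x)$, write $\langle F\rangle=\int_ML(M)F(x)$, where $\int_Mx^m=1$. Put
$$T(x_1,x_2)=\frac{e(\nu)}{L(\nu)}=\tanh(s_1+s_2)\tanh(s_1-s_2).$$
The fiber integral of the vertical $L$-class of $\mathcal C\to M$ is $\pm\langle T(x_1,\cdot)\rangle$. Apply Theorem E(a) to the pullbacks of this bundle over all closed oriented manifolds mapping to $M$. Such manifolds span the rational homology of $M$, so
$$\langle T(x_1,\cdot)\rangle\ \text{ is constant modulo }x_1^{m+1}. \tag{5}$$

By Theorem C, $M$ is the union of a disc about a point and a normal disc bundle about its cut locus, glued by a map commuting with $-1$. So $M$ has an involution fixing exactly that point and its cut locus. The involution acts trivially on cohomology, and Theorem E(b) gives
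$$\langle 1-T(0,\cdot)^2\rangle=0. \tag{6}$$

The series $\tanh$ and the $L$-polynomials have coefficients in $\mathbf Z_{(2)}$. Use the coordinate $\rho=\tanh^2\sqrt x$. Since $\mu\equiv2\pmod{4t}$,
$$T\equiv\frac{\rho_1-\rho_2}{1-\rho_1\rho_2}\pmod{4t}.$$
Thus (5) gives $\langle\rho^{j-1}\rangle\equiv\langle\rho^{j+1}\rangle$ for $1\le j\le m$. Also $\langle\rho^m\rangle=1$ and $\langle\rho^{m+1}\rangle=0$. Hence, for every series $F$ over $\mathbf Z_{(2)}$,
$$\langle(1-T(0,\cdot)^2)F\rangle\equiv[\rho^m]F\pmod{4t}, \tag{7}$$
where $[\rho^m]$ denotes the coefficient of $\rho^m$.

Let
$$g(x)=\frac{\tanh2\sqrt x}{2\sqrt x}=\sum g_jx^j=1-\frac43x+\frac{32}{15}x^2-\cdots,\qquad g_j\in4^j\mathbf Z_{(2)} .$$
Differentiating $T=\tanh\big(\frac12\log\cosh2s_1-\frac12\log\cosh2s_2\big)$ gives
$$\partial_{x_1}T(0,x)=\big(1-T(0,x)^2\big)\big[(1+t)g(tx)-t\,g((1+t)x)\big].$$
Suppose $t\ne0$. By (5), $\langle\partial_{x_1}T(0,\cdot)\rangle=0$. Subtract (6) and divide by $-t(1+t)$. This yields
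$$\Big\langle(1-T(0,\cdot)^2)\sum_{j\ge2}g_j\big((1+t)^{j-1}-t^{j-1}\big)x^j\Big\rangle=0 .$$
Modulo $64t$, the sum is $Y=g-1+\frac43x$, and $Y$ is divisible by $32$. So (7) gives
$$[\rho^m]Y\equiv0\pmod{64t}. \tag{8}$$

To evaluate this coefficient, expand $Y=\sum_{j\ge2}c_j\omega^j$ in
$$\omega=\sinh^22\sqrt x=\frac{4\rho}{(1-\rho)^2}.$$
Here $c_2=2/15$ and $c_3=-1/7$. Every $c_j$ lies in $\mathbf Z_{(2)}$, because $Y$ is a series over $\mathbf Z_{(2)}$ in $\tanh^22\sqrt x=\omega/(1+\omega)$. We obtain
$$[\rho^m]Y=\sum_{j\ge2}4^jc_j\binom{m+j-1}{2j-1}=\binom{m+1}3\sum_{j\ge2}4^jc_jq_j,$$
where
$$q_j=\frac{6\,(j-2)!^2}{(2j-1)!}\binom{m+j-1}{j-2}\binom{m-2}{j-2}.$$

In the last sum, the term $j=2$ has valuation $5$. Since $q_3=(m^2-4)/20$, the term $j=3$ has valuation $4$ for odd $m$, and at least $6$ for even $m$. For $j\ge4$, the valuation is at least
$$j+2+v_2((j-2)!)-v_2(j-1)\ge6 .$$
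So the sum has valuation $4$ for odd $m$ and $5$ for even $m$.

On the other hand, $v_2\binom{m+1}3$ is at most $\log_2(m+1)$ for odd $m$, and equals $v_2(m)-1$ for even $m$. In both cases (8) gives
$$v_2(t)\le\log_2(m+1)-2<m-2,$$
contrary to Lemma 8. $\Box$

This proves Lemma 1 in the quaternionic case.

*The Cayley case.* Let $k=8$ and $m=2$.

**Lemma 10.** *For one choice of the sign of $x$, we have $p_2(\nu)=-6(x_1+x_2)$. Moreover, $M$ is homotopy equivalent to $\mathbf{Ca}P^2$, $\lambda=-1$, and $\mu=6q$ with $q$ odd.*

*Proof.* Write $p_2(\nu)=c(x_1+x_2)$. Let $\Theta$ be the vertical tangent bundle of $\mathcal C\to M$, so that $\nu\oplus\Theta$ is the pullback of $TM$ from the second factor. From $e(\nu)e(\Theta)=\pm3x_2^2$ we get $e(\Theta)=\pm(x_1+2x_2)$.

A cut locus is a homotopy $8$-sphere, so its $p_2$ vanishes. Thus $p_2(M)=cx$ and $p_2(\Theta)=-cx_1$. The product formula now gives $p_4(M)=(c^2+3)x^2$. The signature theorem reads
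$$381(c^2+3)-19c^2=14175,$$
so $c=\pm6$.

Oriented bundles of rank $8$ over $S^8$ are classified by their Euler class and $p_2$. Hence the normal bundle of a cut locus is the Hopf bundle. Its Thom space $M$ is therefore homotopy equivalent to $\mathbf{Ca}P^2$.

Modulo $3$, the Steenrod powers $\mathcal P^1$, $\mathcal P^2=-\mathcal P^1\mathcal P^1$ and $\mathcal P^3$ annihilate $x$. So they annihilate the Thom class of $\eta\oplus V$, which is the coboundary of $y$. By Wu's formula, $p_j(\eta\oplus V)\equiv0$ for $1\le j\le3$. Hence $p_3(V)\equiv-e^6\pmod 3$. Now (4) and Lemma 7 give $\lambda=-1$, $3\mid\mu$ and $\mu\equiv2\pmod4$. $\Box$

We fix this sign of $x$ and must show that $q=1$. The relations of $H$ give
$$a^3=0,\qquad \varepsilon^2=\mu a\varepsilon+3a^2 . \tag{9}$$
By Lemma 7, $H$ is free over $\mathbf Z[a]/(a^3)$ with basis $e^j,e^ju$ for $0\le j\le3$. The class $e^3(a\varepsilon-\mu a^2)$ is annihilated by $e$, and its product with $u$ generates the top degree. After a choice of sign, therefore,
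$$z=e^3(a\varepsilon-\mu a^2)=\tfrac13e^7\big((\mu^2+3)a-\mu\varepsilon\big). \tag{10}$$

We now use the twice covered geodesics. Their negative bundle is $V\oplus\mathcal N$, where $\mathcal N$ has rank $22$ and consists of fields that change sign after one period. We compute its equivariant Euler class $e(\mathcal N)\in H^{22}(G;\mathbf Q)$ in two ways.

**Lemma 11.** *There are integers $B\equiv1\pmod4$ and $C$ such that*
$$2e(\mathcal N)=\pm e^3\Big(\frac B{64}\varepsilon-\big(\mu+\tfrac32\big)a\Big)\Big(\frac32a+\frac C{16}\varepsilon\Big).$$

*Proof.* Give the symplectic bundle of Jacobi fields over $G$ a compatible Hermitian structure. On each geodesic, the spaces $\Lambda_t$ of fields vanishing at $t$ form a smooth positive $\pi$-periodic loop of Lagrangians. Call such a loop *admissible* if $\dim(\Lambda_t\cap\Lambda_{t+\pi/2})=\kappa$ for all $t$, and all other pairs of distinct times give transversal spaces. Call it *standard* if
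$$\Lambda_t=\exp(it)D\oplus\exp(2it)K$$
for an orthogonal splitting $\Lambda_0=D\oplus K$.

We claim that the admissible loops with a given flag $K=\Lambda_0\cap\Lambda_{\pi/2}\subset\Lambda_0$ form a contractible space. Written as graphs over $i\Lambda_0$, they are the $\pi$-periodic symmetric matrix functions $S$ with the following properties.

1. The only singularities of $S$ are simple poles at $0$ and $\pi/2$. The first residue is negative definite, and the second is negative semidefinite with kernel $D$.
2. $S'>0$ away from the poles, and $S_D'(\pi/2)>0$.
3. $S(t+\pi/2)-S(t)$ has rank $n-\kappa$.

The remaining transversality conditions follow from these, since such a positive loop meets every Lagrangian $n+\kappa$ times, counted with multiplicity.

Put $\Gamma_\tau=I_D\oplus\tau I_K$. All three properties are preserved by the deformation
$$\Gamma_\tau S\,\Gamma_\tau-(1-\tau^2)\cot2t\,(0\oplus I_K),\qquad 1\ge\tau\ge0 .$$
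Afterwards we deform $S_D$ linearly to $-\cot t\,I_D$. This proves the claim.

The inclusion of the standard loops in the admissible loops is thus a weak homotopy equivalence. Both classes are invariant under shifts of $t$. Hence our family over $G$ can be deformed to a family of standard loops.

A positive loop of Lagrangians determines a Jacobi equation, depending continuously on the loop. During the deformation, its periodic and antiperiodic nullities stay equal to $2n$ and $0$. So $V$ and $\mathcal N$ do not change up to isomorphism. For a standard loop, the equation has curvature $4$ and holonomy $1$ on $K$, and curvature $1$ and holonomy $-1$ on $D$. Therefore
$$\mathcal N\cong\big(V\otimes\operatorname{span}(\cos t,\sin t)\big)\oplus\mathcal D,$$
where $\mathcal D$ is an equivariant bundle of rank $8$ whose underlying bundle on $UM$ is the pullback of $\Theta$.

Here the circle acts on $UM$ with weight two, and the integral equivariant cohomology in degree $8$ is generated by $u$ and $(e/2)^4$. Since $e(\Theta)$ pulls back to $\pm3x$, we get
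$$e(\mathcal D)=\pm\big(\tfrac32a+\tfrac C{16}\varepsilon\big)$$
with $C$ an integer. The first summand of $\mathcal N$ has Euler class
$$\pm\frac e2\Big(\frac{e^6}{64}-\frac{e^4}{16}p_1(V)+\frac{e^2}4p_2(V)-p_3(V)\Big).$$
We have $p_1(V)\in\mathbf Ze^2$, $p_2(V)\in-6a+\mathbf Z\varepsilon$ and $p_3(V)=e^2(\mu a-\varepsilon)$. The lemma follows. $\Box$

**Lemma 12.** $\displaystyle 2e(\mathcal N)=\pm\Big(\frac{255}{128}z-\frac{5\mu}{2048}e^{11}\Big)$.

*Proof.* Restriction to the first critical level, followed by the Thom isomorphism, defines a $\mathbf Q[e]$-linear map
$$\phi:H^j_{S^1}(\Omega,M;\mathbf Q)\to H^{j-7}(G;\mathbf Q).$$
In degree $29$, its kernel is spanned by the image $U$ of the Thom class of the second critical level.

We have $H^j(UM)=0$ for $j=1,2,21,22$. Hence $U$ restricts to a generator of $H^{29}(\Omega,M)\cong\mathbf Z$, and $H^{30}(\Omega,M)\cong H^{23}(UM)\cong\mathbf Z$. Let $\tau\in H^{29}_{S^1}(\Omega,M)$ be the integral over the circle of a generator of the latter group. We choose its sign so that $\phi\tau=z$.

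Let $\delta:H^*(M;\mathbf Q)[e]\to H^{*+1}_{S^1}(\Omega,M;\mathbf Q)$ be the coboundary. The submanifold $S(V)\subset E$ is dual to $e$. So, with a suitable orientation, $\phi\delta(x^j)=eh_{j-1}$. By (10),
$$\tau=\delta W+NU,\qquad W(x,e)=\tfrac13e^6\big((\mu^2+3)x^2-\mu e^4x\big),$$
for some number $N$. The class $\delta W$ is divisible by $e$ and so vanishes in ordinary cohomology. Thus $|N|$ is the divisibility of $\tau$ in $H^{29}(\Omega,M)$, which is a homotopy invariant of $M$.

Let $\psi:\Omega\to\Omega$ traverse each loop twice. Then $\psi^*e=e/2$ and $\phi\psi^*U=\pm e(\mathcal N)$. Since $H^{30}(\Omega,M)$ has rank one, $\psi^*\tau=N'\tau$, where $N'$ is again a homotopy invariant. Applying $\phi\psi^*$ to the formula for $\tau$ gives
$$\pm N\,e(\mathcal N)=N'z-\frac1{64}\Big(z+\frac{5\mu}{16}e^{11}\Big). \tag{11}$$

By Lemma 10, we may compute $|N|$ and $N'$ on $M_0$. There $G$ fibers over the space of projective lines, which is another copy of $\mathbf{Ca}P^2$, and $\eta\oplus V$ is pulled back from that space. So $p_1(\eta\oplus V)$ and $p_3(\eta\oplus V)$ vanish, and $p_2(\eta\oplus V)$ has cube zero. By (9), only multiples of $a$ have cube zero in this degree. Hence on $M_0$,
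$$p_1(V)=-e^2,\qquad p_2(V)=\varepsilon-6a,\qquad \mu=6 .$$

The bundles $V$ and $\mathcal D$ on $M_0$ come from the vector and spin representations of $\mathrm{Spin}(7)$. So $e(\mathcal D)=\pm(p_1(V)^2-4p_2(V))/16$. Thus $B=85$ and $C=-3$. Multiplying out by (9), we obtain the asserted formula on $M_0$.

The classes $z$ and $e^{11}$ are independent, so comparison with (11) gives $|N|=N'=4$. With these values, (11) is the asserted formula on $M$. $\Box$

Now compare the coefficients of $e^3a^2$ and $e^3a\varepsilon$ in Lemmas 11 and 12, using (9) and (10). With $\mu=6q$, this gives
$$BC=768+3072q\mp4095q,$$
$$B-(16q+4)C=\pm(85+1020q^2)-192q-768q^2 .$$
Since $B\equiv1\pmod4$, the upper signs hold. So the polynomial
$$F(X)=X^2-(252q^2-192q+85)X+(16q+4)(1023q-768)$$
has the integer roots $B$ and $-(16q+4)C$.

If $q=-1$, its discriminant is $193873$. This lies strictly between $440^2$ and $441^2$, which is impossible.

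Suppose $|q|\ge3$. Then
$$F(58)=1752q^2+2940q-4638>0,\qquad F(71)=-1524q^2+5436q-4066<0 .$$
Also $F(X)\equiv X(X-1)\pmod{12}$. So one root is $60$, $61$, $64$ or $69$. The corresponding values of $F/12$ are
$$(q-1)(104q+381),\quad 83q^2+293q-378,\quad 20q^2+341q-368,\quad -85q^2+421q-348 .$$
None of these vanishes at an integer $q\neq1$.

Therefore $q=1$, and $(\lambda,\mu)=(-1,6)$ for both $M$ and $M_0$. Lemma 1 is proved in all cases, and with it the Main Theorem. $\Box$
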